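\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Sharp rarefaction of random real submanifolds]{Determinantal correlations and random real submanifolds of polarized manifolds: sharp rarefaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a positive real line bundle over a real projective manifold of dimension $n$, and consider the real zero locus of $r\le n$ independent Gaussian sections of $kL$. Its Betti numbers have mean of order $k^{n/2}$ and are at most of order $k^n$. We determine their upper tails throughout this range, up to constants in the exponent: for $Ck^{n/2}\le R\le ck^n$, the probability that a given Betti number, or the sum of them all, is at least $R$ has logarithm of order $-R^{1+2/n}/k$. In particular, the zero locus is maximal in the sense of Smith and Thom with probability at most $e^{-ck^{n+1}}$. The proof bounds the correlation functions of the determinantal point process attached to $L$ from below, using the Monge--Amp\`ere measure of a weight built from the random section.
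\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Harnack's theorem a smooth real plane curve of degree $k$ has at most $\frac12(k-1)(k-2)+1$ components, and the curves attaining this bound are the subject of the first part of Hilbert's sixteenth problem. In higher dimensions the corresponding bound is the \emph{Smith--Thom inequality}: the total mod $2$ Betti number of the real locus is at most that of the complex locus. A real variety is called \emph{maximal} when equality holds.

A randomly chosen variety is far from maximal. Gayet and Welschinger showed that the expected Betti numbers of a random real hypersurface of degree $k$ in an $n$-dimensional manifold have order $k^{n/2}$, the square root of the maximal order \cite{GW14,GW16}. They also discovered that maximal curves are exponentially rare \cite{GW11}. This phenomenon of \emph{rarefaction} was extended to all dimensions by Diatta and Lerario \cite{DL} and by Ancona \cite{An1,An2}. The exponents obtained in these works grow at most linearly in $k$, and the true order of magnitude has remained unknown. We determine it here, in every dimension and codimension and at every scale between $k^{n/2}$ and $k^n$.

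The proof involves determinants familiar from a different subject. In \cite{Be} Berman studied the determinantal point process whose correlation functions are
\begin{equation}\label{eq:corr}
\rho_k^{(M)}(x_1,\dots,x_M)=\det\big(K_k(x_i,x_j)\big)_{i,j\le M},
\end{equation}
where $K_k$ is the Bergman kernel of the $k$th power of a line bundle. He showed that this process is governed by the Monge--Amp\`ere operator. One perturbs the Hilbert norm, reads off the effect on a Gram determinant, and compares the Bergman kernel with a plurisubharmonic weight adapted to the perturbation. That weight need not be smooth.

The same determinants are the denominators in the Kac--Rice formula, since they measure how independent the values of a Gaussian section at $x_1,\dots,x_M$ are. A zero locus with large Betti numbers must be nearly singular at many points. To charge a separate probabilistic cost to each of them we need a \emph{lower} bound on \eqref{eq:corr}, at points which depend on the section and may cluster badly. We obtain it by a similar perturbation of the Hilbert norm, concentrated on these points.

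\subsection{Statement of the main results}

Let $X$ be a connected compact complex manifold of dimension $n\ge1$, with an antiholomorphic involution whose fixed locus $\R X$ is not empty. Let $L$ be a real holomorphic line bundle on $X$, with a real smooth metric $e^{-\phi}$ of positive curvature $\omega=dd^c\phi$. We equip $H_k:=H^0(X,kL)$ with the norm
\[
\|s\|^2=k^n\int_X|s|^2\,\omega^n,
\]
where $|s|$ is the pointwise norm. The factor $k^n$ has no effect on the law of the zeros. The real sections form a Euclidean space $\R H_k$.

Fix $1\le r\le n$, let $s=(s_1,\dots,s_r)$ be a standard Gaussian vector in $(\R H_k)^r$, and set
\[
Z_s=\{x\in\R X:\ s(x)=0\}.
\]
For large $k$ this is almost surely a submanifold of codimension $r$. We write $b_i$ for Betti numbers with coefficients in any fixed field, and $b_*=\sum_ib_i$.

\subsubsection{Tails of the Betti numbers}

\begin{thm}\label{thm:upper}
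There are $c,C,k_0>0$, depending only on $(X,L,\phi)$, such that for all $k\ge k_0$ and all $R\ge Ck^{n/2}$,
\[
\Prob\big(b_*(Z_s)\ge R\big)\le\exp\big(-c\,R^{1+2/n}/k\big).
\]
\end{thm}

The exponent is attained even if the topology of the components is prescribed.

\begin{thm}\label{thm:lower}
Let $\Sigma\subset\R^n$ be a closed connected submanifold of codimension $r$ with trivial normal bundle. Let $N_\Sigma(Z_s)$ be the number of components of $Z_s$ diffeomorphic to $\Sigma$. There are $c,C,k_0>0$ such that for all $k\ge k_0$ and $k^{n/2}\le R\le ck^n$,
\[
\Prob\big(N_\Sigma(Z_s)\ge R\big)\ge\exp\big(-C\,R^{1+2/n}/k\big).
\]
\end{thm}

Take for $\Sigma$ a point, a sphere, or a product of two spheres embedded as a hypersurface of $\R^{n-r+1}$. The two theorems then give the following.

\begin{cor}\label{cor:betti}
For each $0\le i\le n-r$, all large $k$ and $Ck^{n/2}\le R\le ck^n$,
\[
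e^{-CR^{1+2/n}/k}\le\Prob\big(b_i(Z_s)\ge R\big)\le\Prob\big(b_*(Z_s)\ge R\big)\le e^{-cR^{1+2/n}/k}.
\]
\end{cor}

\subsubsection{Rarefaction of maximal submanifolds}

By the Lefschetz theorem and adjunction, the complex zero locus has total Betti number $\binom{n-1}{r-1}(L^n)k^n+O(k^{n-1})$. Hence the top of the range in Theorems \ref{thm:upper} and \ref{thm:lower} reads as follows.

\begin{cor}\label{cor:max}
For every $\epsilon>0$ and all sufficiently large $k$,
\[
\Prob\big(b_*(Z_s)\ge\epsilon k^n\big)\le\exp\big(-c\,\epsilon^{1+2/n}k^{n+1}\big).
\]
For small $\epsilon$ the opposite inequality holds with another constant in place of $c$. In particular, $Z_s$ is maximal with probability at most $e^{-ck^{n+1}}$.
\end{cor}

We add three comments.
\begin{itemize}
\item No real-analyticity of $\phi$ is needed, and no logarithmic factor is lost. At the bottom of the range Theorem \ref{thm:upper} gives $e^{-ck^{n/2}}$, whose exponent is the volume of $\R X$ in units of the correlation length $k^{-1/2}$.
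\item The exponent does not depend on the codimension.
\item The main step, Theorem \ref{thm:select}, is deterministic. Roughly, it says that among any collection of zeros of a holomorphic system with Jacobian at least $e^{-D}$, a definite fraction can be interpolated at the much smaller cost $e^{\eta D}$.
\end{itemize}

\subsection{Relation to previous results}

Gayet and Welschinger \cite{GW11} proved, using laminar currents, that curves on a real surface whose number of components is within $O(k)$ of the maximum have probability at most $e^{-ck}$. For Kostlan polynomials, Diatta and Lerario \cite{DL} showed that the zero set is with high probability isotopic to that of a polynomial of lower degree. This gives the bound $e^{-ck}$ for the event $b_*\ge\epsilon k^n$. Ancona \cite{An1,An2} treated general $X$ and complete intersections. For smooth metrics he obtained $O(k^{-\infty})$ for that event and $e^{-c\sqrt k\log k}$ near the maximum, and for real-analytic metrics he obtained $e^{-ck}$. To our knowledge these are the best earlier bounds for $n\ge2$.

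The approximation method discards every section that is close to the discriminant, and a single nearly singular point suffices for that. At level $R$ it can therefore only produce an exponent of order $R^{2/n}/k$. Theorem \ref{thm:upper} multiplies this exponent by $R$. The speed $k^{n+1}$ is familiar from the large deviations of the \emph{complex} zero current of one section, due to Shiffman, Zelditch and Zrebiec \cite{SZZ}; see \cite{Bu} for real polynomials in one variable. For $n\ge2$, however, the zero current does not by itself bound the real Betti numbers.

Several ingredients are borrowed. Bounding Betti numbers by the critical points of a fixed Morse function, counted through the Kac--Rice formula, is the method of \cite{GW15,GW16}. The proof of Theorem \ref{thm:lower} is a high-frequency form of the barrier method of Nazarov and Sodin \cite{NS}, which was adapted to line bundles in \cite{GW14,GW15}. Theorem \ref{thm:select} uses the convexity of the Monge--Amp\`ere energy along Bergman geodesics \cite{Do} and Fekete's device of maximizing a determinant. The link between Gram determinants and energy is the theme of \cite{BB}. The statement of Theorem \ref{thm:select} is modelled on Lech's inequality $e(I)\le n!\,\dim(\mathcal O/I)$ between the multiplicity and the colength of an ideal \cite{Le}.

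\subsection{Relations to recent developments}

Degenerating Kac--Rice denominators are also the obstacle to the finiteness of moments of the number of zeros or critical points of a Gaussian field. Gass and Stecconi \cite{GS} and Ancona and Letendre \cite{AL} overcame it for each fixed number of points by multivariate interpolation. Here the number of points can be as large as $k^n$, and we need constants which do not depend on it. This is why we select a well-behaved subset of the zeros instead of treating all configurations. For typical fluctuations of complex common zeros, see Guo's central limit theorems \cite{Gu}.

\subsection*{Organization}

Section \ref{sec:examples} spells out the results for polynomials, and Section \ref{sec:peak} recalls peak sections. In Section \ref{sec:polar} we encode the topology of $Z_s$ in the zeros of a holomorphic system and attach a plurisubharmonic weight to them. Section \ref{sec:corr} contains the lower bound for correlations. Theorems \ref{thm:upper} and \ref{thm:lower} are proved in Section \ref{sec:tails}, and Section \ref{sec:outlook} lists what remains open.

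\subsection{Notation and general setup}

Throughout, $k$ is large. The letters $c,C$ denote positive constants which may change from line to line. They depend only on $(X,L,\phi)$ and on auxiliary data fixed once and for all. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Distances $d(\cdot,\cdot)$, balls $B(x,\cdot)$ and volumes in $X$ refer to $\omega$, and $\nabla$ is the Chern connection.

\subsubsection*{Normal charts}

Each $x\in X$ is the centre of holomorphic coordinates $z$ on a ball of fixed radius $\varrho_0$, with a holomorphic frame $e_x$ of $L$ such that
\begin{equation}\label{eq:normal}
|e_x|^2=e^{-\phi(z)},\qquad c|z|^2\le\phi(z)\le C|z|^2 .
\end{equation}
The derivatives of $\phi$ are bounded, and $|z|$ is comparable to $d(\cdot,x)$, uniformly in $x$. If $x$ is real, we take the chart and the frame to be real.

\subsubsection*{Bergman kernels}

If $(f_i)$ is an orthonormal basis of $H_k$, then $\rho_k^{(1)}=\sum|f_i|^2$. The form $\Theta_k:=k\omega+dd^c\log\rho_k^{(1)}$ is the pull-back of the Fubini--Study form under the Kodaira map. By the theorem of Tian and Zelditch \cite{Ti,Ze},
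\begin{equation}\label{eq:tian}
c\le\rho_k^{(1)}\le C,\qquad \tfrac12k\omega\le\Theta_k\le2k\omega .
\end{equation}
The submean inequality in a normal chart gives, for $f\in H_k$,
\begin{equation}\label{eq:submean}
|f(x)|^2\le Ck^n\int_{B(x,k^{-1/2})}|f|^2\omega^n\le C\|f\|^2 .
\end{equation}

\subsubsection*{Monge--Amp\`ere measures}

A function $u$ is $\Omega$-psh if it is quasi-plurisubharmonic and $\Omega+dd^cu\ge0$. We use three standard facts.
\begin{enumerate}
\item[(P1)] If $u,v$ are bounded $\Omega$-psh functions on a compact K\"ahler manifold $(Y,\Omega)$ of dimension $m$, then $(\Omega+dd^cu)^m$ has total mass $\int_Y\Omega^m$, and the comparison principle holds \cite{Ko}:
\[
\int_{\{u<v\}}(\Omega+dd^cv)^m\le\int_{\{u<v\}}(\Omega+dd^cu)^m .
\]
\item[(P2)] Let $u$ be psh near a closed ball in $\C^m$ centred at $0$, locally bounded away from $0$, with $u\le\log|\zeta|^2+O(1)$. If $v$ is a bounded psh function equal to $u$ near the boundary, then $(dd^cv)^m$ has mass at least $1$ on the ball. This follows from Stokes' theorem and Demailly's comparison theorem for Lelong numbers \cite[Ch.~III, \S7]{De}.
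\item[(P3)] For a K\"ahler form $\Theta$ on $X$ and a smooth $\Theta$-psh function $w$, put
\[
\mathcal E(w)=\frac1{n+1}\sum_{j=0}^n\int_Xw\,(\Theta+dd^cw)^j\wedge\Theta^{n-j}.
\]
The differential of $\mathcal E$ at $w$ is $(\Theta+dd^cw)^n$. The function $t\mapsto\mathcal E(w_t)$ is convex whenever $(x,t)\mapsto w_{\operatorname{Re}t}(x)$ is smooth and $\Theta$-psh on $X\times\C$ \cite{Do,BB}.
\end{enumerate}

\section{Examples}\label{sec:examples}

\subsection{Kostlan polynomials}

For $\mathcal O(1)\to\PP^n$ with the Fubini--Study metric, each $s_a$ is, up to a constant factor,
\[
\sum_{|\alpha|=k}g_\alpha\binom{k}{\alpha}^{1/2}x_0^{\alpha_0}\cdots x_n^{\alpha_n},
\]
with independent real standard Gaussians $g_\alpha$. For $r=n$, Corollary \ref{cor:betti} describes the upper tail of the number of real solutions of a Kostlan--Shub--Smale system. For $n=2$ and $r=1$ it says that a random plane curve has at least $R$ components with probability between $e^{-CR^2/k}$ and $e^{-cR^2/k}$, when $Ck\le R\le ck^2$. The curves attaining Harnack's bound have probability at most $e^{-ck^3}$.

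\subsection{A Coulomb gas picture}

The following heuristic explains the exponent and is not used in the proofs. When $n=1$ the complex zeros behave like a gas of charges of density $k$. Placing $R$ of them on the real circle empties a strip of width $R/k$, at an electrostatic cost of order $R^2\cdot R/k$. Equivalently, the section becomes of size $e^{-T}$ along the circle, where $T=R^2/k$.

In dimension $n$, about $(kT)^{n/2}$ orthonormal sections are larger than $e^{-T}$ somewhere on $\R X$. Damping all of them costs $T(kT)^{n/2}$ and leaves room for $R=(kT)^{n/2}$ components. Theorem \ref{thm:upper} says that no degeneration of the section produces topology more cheaply.

\section{$L^2$-estimates for $\bar\partial$ and peak sections}\label{sec:peak}

Fix a radial cut-off function $\chi$, supported in $|z|<\varrho_0$ and equal to $1$ for $|z|\le\varrho_0/2$. The next construction is standard; compare \cite{Ti} and \cite[Section 5.2]{Be}.

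\begin{lem}\label{lem:peak}
There is $c_0>0$ with the following property. Let $x\in\R X$, and let $q$ be an entire function on $\C^n$, real on $\R^n$, with $|q(z)|\le Ae^{c_0k|z|}$. Then there is $\sigma\in\R H_k$ with $|\sigma-\chi qe_x^k|\le CAe^{-ck}$ on $X$.
\end{lem}

\begin{proof}
The form $g=qe_x^k\,\bar\partial\chi$ is supported where $|z|\ge\varrho_0/2$. For small $c_0$, \eqref{eq:normal} gives $|g|\le CAe^{-ck}$. The curvature of $kL-K_X$ is at least $k\omega/2$, so the H\"ormander--Kodaira estimate \cite[Ch.~VIII]{De} yields $u$ with $\bar\partial u=g$ and $\int|u|^2\omega^n\le C\int|g|^2\omega^n$. The Bochner--Martinelli formula on balls of radius $k^{-1/2}$ gives
\[
\sup|u|^2\le Ck^n\int|u|^2\omega^n+C\sup|g|^2\le CA^2e^{-ck}.
\]
Take for $\sigma$ the real part of the holomorphic section $\chi qe_x^k-u$.
\end{proof}

\begin{cor}\label{cor:jets}
Every real $1$-jet at $x\in\R X$ is the jet of some $\sigma\in\R H_k$ with
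\[
\|\sigma\|\le C\big(|\sigma(x)|+k^{-1/2}|\nabla\sigma(x)|\big).
\]
\end{cor}

\begin{proof}
Apply the lemma to $q=1,\sqrt k\,z_1,\dots,\sqrt k\,z_n$. The resulting sections have bounded norms. By the Cauchy estimates their $1$-jets at $x$ are exponentially close to those of $qe_x^k$. Now take linear combinations.
\end{proof}

\section{Polar systems and their Monge--Amp\`ere measures}\label{sec:polar}

\subsection{From Betti numbers to zeros}

\begin{lem}\label{lem:data}
There are a Morse function $p$ on $\R X$, a power $E$ of $L$, and finitely many open sets $W$ whose union is $\R X\setminus\operatorname{Crit}(p)$, with the following property. To each $W$ are attached real holomorphic sections $\xi_2,\dots,\xi_n$ of $TX\otimes E$ over $X$ which form a basis of $\ker dp$ at each point of $W$, and
\begin{equation}\label{eq:nu}
\int_W\frac1\nu<\infty,\qquad\text{where }\nu:=|\xi_2\wedge\dots\wedge\xi_n| .
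\end{equation}
For $n=1$ there are no $\xi_j$, and $\nu=1$.
\end{lem}

\begin{proof}
Let $(t_j)$ be a real basis of sections of a very ample power of $L$, and let $t=\sum t_j^2$. Then $t$ has no real zero, and the functions $t_it_j/t$ embed $\R X$ in a Euclidean space. So a generic linear combination $p=t'/t$ of them is a Morse function. The form $\beta=t^2dp$ is a real holomorphic $1$-form on $X$ with values in a power of $L$.

After a twist by a power of $L$, the bundle $TX$ is generated by real global sections. Cover $\R X$ by finitely many open sets $U$, on the closure of each of which $n$ such sections $\partial_1,\dots,\partial_n$ form a frame. For each $U$ and each ordering of the frame put
\[
W=\{x\in U:\ 2|\beta(\partial_1)|>\max_j|\beta(\partial_j)|\},\qquad \xi_j=\beta(\partial_1)\partial_j-\beta(\partial_j)\partial_1 .
\]
On $W$ we have $\nu\ge c|dp|^{n-1}$. As $p$ is a Morse function on an $n$-dimensional manifold, $|dp|^{1-n}$ is integrable.
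\end{proof}

Fix one of the sets $W$. To accommodate Lagrange multipliers we introduce
\[
Y=X\times\PP^{r-1},\qquad m=\dim Y=n+r-1,\qquad\Omega=k\omega+\omega_{FS}.
\]
Let $\pi:Y\to X$ be the projection, and put $\widetilde W=W\times\R\PP^{r-1}$. The \emph{polar system} of $s$ is
\[
F_s(x,[\lambda])=\Big(s(x),\ \big(k^{-1/2}\,\lambda\cdot\nabla_{\xi_j}s(x)\big)_{j=2}^n\Big).
\]
It is a smooth section, over all of $Y$, of the Hermitian bundle of rank $m$
\[
\mathcal V=(kL)^{\oplus r}\oplus\big(kL+E+\mathcal O(1)\big)^{\oplus(n-1)},
\]
and it is real over the real locus $\R Y$. At a zero $y\in\R Y$, let $J(y)$ be the absolute value of the determinant of $dF_s:T_y\R Y\to\R\mathcal V_y$. Here lengths on $Y$ are measured with $\Omega$. Let $\mathcal N_W$ be the number of zeros of $F_s$ in $\widetilde W$.

\begin{lem}\label{lem:morse}
Almost surely, for every $W$ the zeros of $F_s$ in $\widetilde W$ are finite in number and have $J>0$, and $b_*(Z_s)\le\sum_W\mathcal N_W$.
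\end{lem}

\begin{proof}
By Corollary \ref{cor:jets}, the linear maps $s\mapsto s(x)$ and $s\mapsto F_s(y)$ are onto for $x\in\R X$ and $y\in\widetilde W$. By Sard's theorem, almost surely $s$ vanishes transversally on $\R X$ and $F_s$ vanishes transversally on $\widetilde W$. Almost surely $Z_s$ also avoids the finite set $\operatorname{Crit}(p)$.

A point $x\in Z_s\cap W$ is critical for $p|_{Z_s}$ exactly when $\lambda\cdot ds=\mu\,dp$ at $x$ for some $\lambda\ne0$ and $\mu\neq0$. This means that $F_s(x,[\lambda])=0$, and $[\lambda]$ is then unique. In local coordinates, the Hessian of $p|_{Z_s}$ is a nonzero multiple of the restriction of $Q=\lambda\cdot\operatorname{Hess}s-\mu\operatorname{Hess}p$ to $T_xZ_s$. If $v\ne0$ were in its kernel, then $Q(v,\cdot)=-\dot\lambda\cdot ds$ for some $\dot\lambda$. Differentiating the identities $dp(\xi_j)=0$ shows that $(v,\dot\lambda)$ would lie in the kernel of $dF_s$, which is impossible. So $p|_{Z_s}$ is a Morse function, and the Morse inequalities apply.
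\end{proof}

The connection prevents $F_s$ from being holomorphic, but it is so after a controlled change of frame.

\begin{lem}\label{lem:local}
Every $y=(x,[\lambda])\in Y$ is the centre of holomorphic coordinates $\zeta$, $|\zeta|\le1$, and of a smooth frame of $\mathcal V$, such that the following hold uniformly in $k$, $y$ and $s$.
\begin{enumerate}
\item[(i)] $\Omega$ is comparable to the Euclidean metric.
\item[(ii)] The matrix of the metric of $\mathcal V$ and its inverse are bounded in $C^2$.
\item[(iii)] $F_s$ is represented by a holomorphic map $\Phi$, and
\[
\|\Phi\|_{C^2}\le C\sup_{B(x,k^{-1/2})}|s| .
\]
\end{enumerate}
If $y$ is real, the chart and the frame may be chosen real. Moreover, if $F_s\not\equiv0$, then $dd^c\log|F_s|^2\ge-C_1\Omega$ on $Y$.
\end{lem}

\begin{proof}
Use a large fixed multiple of $\sqrt k\,z$, where $z$ is a normal chart at $x$, together with an affine chart of $\PP^{r-1}$. Trivialize $E$ and $\mathcal O(1)$ by holomorphic frames with bounded weights, and write $s=fe_x^k$. Then
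\[
k^{-1/2}\lambda\cdot\nabla_{\xi_j}s=\big(k^{-1/2}\lambda\cdot\xi_jf-\sqrt k\,(\xi_j\phi)\,\lambda\cdot f\big)e_x^k .
\]
So $F_s$ is obtained from the holomorphic map $\Phi=\big(f,(k^{-1/2}\lambda\cdot\xi_jf)_j\big)$ by a unipotent change of frame. By \eqref{eq:normal}, the functions $k\phi$ and $\sqrt k\,\xi_j\phi$ are bounded in $C^2$ in the variable $\zeta$. This gives (i) and (ii), and (iii) follows from the Cauchy estimates. By (ii), $\Phi$ is a holomorphic section of a Hermitian bundle with bounded curvature, which gives the last assertion.
\end{proof}

\subsection{The weight attached to a set of zeros}

\begin{defn}
A real zero $y=(x,[\lambda])$ of $F_s$ is \emph{$D$-regular} if
\[
J(y)\ge e^{-D}\qquad\text{and}\qquad|s|\le e^D\ \text{ on }B\big(x,3\sqrt{D/k}\big).
\]
\end{defn}

Every zero with $J>0$ is $D$-regular for all sufficiently large $D$. No upper bound on $D$ in terms of $k$ is imposed below. This is possible because the $\xi_j$ are holomorphic on all of $X$.

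\begin{prop}\label{prop:weight}
There is $D_0$ such that the following holds for $D\ge D_0$. Let $P$ be a finite non-empty set of $D$-regular zeros, and put $h(y)=k\,d(\pi(y),\pi(P))^2$. There are a continuous $\Omega$-psh function $\psi$ on $Y$ and disjoint neighbourhoods $B_y$ of the points $y\in P$ such that
\begin{enumerate}
\item[(i)] $-CD\le\psi\le0$, and $\psi$ is constant on $\{h\ge D\}$;
\item[(ii)] each $B_y$ has $\Omega$-diameter at most $e^{-2D}$;
\item[(iii)] $\int_{B_y}(\Omega+dd^c\psi)^m\ge c$ for each $y\in P$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: isolating the zeros.} In the chart of Lemma \ref{lem:local} centred at $y\in P$ we have $\|\Phi\|_{C^2}\le Ce^D$ and $|\det d\Phi(0)|\ge ce^{-D}$. So the least singular value of $d\Phi(0)$ is at least $ce^{-mD}$. By Taylor's formula,
\[
|\Phi(\zeta)|\ge ce^{-mD}|\zeta|\qquad\text{for }|\zeta|\le ce^{-(m+1)D}.
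\]
Put $B_y=\{|\zeta|<e^{-(m+2)D}\}$. For large $D_0$ these sets are disjoint and satisfy (ii). Moreover, $y$ is the only zero in $\overline{B_y}$, and $\log|F_s|^2>-aD$ on $\partial B_y$, where $a=4m+5$. The function
\[
g=\max\{\log|F_s|^2,\,-aD\}
\]
satisfies $dd^cg\ge-C_1\Omega$ and equals $\log|F_s|^2$ near $\partial B_y$. Adding a local potential of $C_1\Omega$ and applying (P2), we get
\begin{equation}\label{eq:mass}
\int_{B_y}(C_1\Omega+dd^cg)^m\ge1 .
\end{equation}

\emph{Step 2: cutting off.} Squared distance functions on $X$ are uniformly semiconcave, and so are their minima. Hence $dd^ch\le C'\Omega$. On $\{h<4D\}$, Lemma \ref{lem:local}(iii) and $D$-regularity give $g\le3D$. On this set define
\[
\psi_0=\max\{g-(a+4)h,\ -(a+1)D\}.
\]
It equals $-(a+1)D$ where $D\le h<4D$, and we extend it by this constant to the rest of $Y$. Then $-(a+1)D\le\psi_0\le3D$ and $dd^c\psi_0\ge-C_2\Omega$, with $C_2=C_1+(a+4)C'$.

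On $B_y$ we have $(a+4)h<D$, so $\psi_0=g-(a+4)h$ there, and
\[
C_2\Omega+dd^c\psi_0\ge C_1\Omega+dd^cg\ge0\qquad\text{on }B_y .
\]
By \eqref{eq:mass}, the function $\psi=(\psi_0-3D)/C_2$ has the required properties.
\end{proof}

\begin{cor}\label{cor:count}
For $D\ge D_0$ and $P$ as above,
\[
|P|\le Ck^n\vol\big\{x\in X:\ d(x,\pi(P))\le\sqrt{D/k}\big\}\le C(kD)^{n/2}.
\]
\end{cor}

\begin{proof}
The measures $(\Omega+dd^c\psi)^m$ and $\Omega^m$ have the same total mass and agree on the open set $\{h>D\}$. So they give the same mass to $\{h\le D\}$, which contains all the $B_y$. This proves the first inequality. The second holds because the $\varrho$-neighbourhood of $\R X$ has volume at most $C\varrho^n$.
\end{proof}

\section{Lower bounds for correlations}\label{sec:corr}

\subsection{Selecting mutually repelling zeros}

Put $k'=\lfloor k/3\rfloor$.

\begin{thm}\label{thm:select}
For every $\eta\in(0,1]$ there is $D_\eta\ge D_0$ such that the following holds for $D\ge D_\eta$. Every finite set $P$ of $D$-regular zeros has a subset $S$ with $|S|\ge c\eta^m|P|$ for which there are sections $\ell_y\in\R H_{k'}$, $y\in S$, with
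\[
|\ell_y(\pi(y))|=1,\qquad\ell_y(\pi(y'))=0\ \ \text{for }y'\in S\setminus\{y\},\qquad\sup_X|\ell_y|\le Ce^{\eta D}.
\]
The constants $c,C$ do not depend on $\eta$.
\end{thm}

\begin{proof}
We may assume that $P$ is not empty. Put $\theta=\eta D$. For $x\in X$ let $\varepsilon_x$ be the evaluation functional at $x$ on $H_{k'}$, normalized to have norm $1$. It is defined up to a phase, and we take it real when $x$ is real.

\emph{Step 1: perturbing the Hilbert norm.} Define
\[
\|f\|_*^2=\|f\|^2+e^{2\theta}\sum_{y\in P}|\varepsilon_{\pi(y)}(f)|^2,\qquad f\in H_{k'} .
\]
Choose an orthonormal basis $(f_i)$ for $\|\cdot\|$ which is orthogonal for $\|\cdot\|_*$, and write $\|f_i\|_*^2=e^{\mu_i}$, so that $\mu_i\ge0$. Let $G$ be the Gram matrix of $(\varepsilon_{\pi(y)})_{y\in P}$, and let $G_S$ denote its principal submatrices. Then
\begin{equation}\label{eq:gram}
\exp\sum_i\mu_i=\det(I+e^{2\theta}G)=\sum_{S\subset P}e^{2\theta|S|}\det G_S .
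\end{equation}
The minors are the normalized correlation functions \eqref{eq:corr}, and by Hadamard's inequality
\[
\det G_S=\frac{\rho_{k'}^{(|S|)}\big((\pi(y))_{y\in S}\big)}{\prod_{y\in S}\rho^{(1)}_{k'}(\pi(y))}\in[0,1].
\]

\emph{Step 2: the perturbed Bergman kernel has small energy.} Write $\Theta=\Theta_{k'}$. By \eqref{eq:tian}, $k\omega/8\le\Theta\le k\omega$. Put
\[
w_t=\log\sum_ie^{-t\mu_i}|f_i|^2-\log\rho_{k'}^{(1)},\qquad w=w_1\le0 .
\]
This path satisfies the hypothesis of (P3), and $w_0=0$. By convexity and \eqref{eq:tian},
\[
\mathcal E(w)\ge\frac{d}{dt}\Big|_{t=0}\mathcal E(w_t)=-\sum_i\mu_i\int_X\frac{|f_i|^2}{\rho_{k'}^{(1)}}\,\Theta^n\ge-C\sum_i\mu_i .
\]
Every term in the definition of $\mathcal E(w)$ is non-positive, so
\begin{equation}\label{eq:energy}
\int_X(-w)\,(\Theta+dd^cw)^n\le C\sum_i\mu_i .
\end{equation}

\emph{Step 3: it is small near the zeros.} Let $\psi$ and $B_y$ be given by Proposition \ref{prop:weight}. The number $e^{w(x)/2}$ is the norm of $\varepsilon_x$ dual to $\|\cdot\|_*$. It is thus at most $e^{-\theta}$ when $x\in\pi(P)$. Since $\Theta\le k\omega$ is the pull-back of the Fubini--Study form, a suitable choice of phase gives $\|\varepsilon_x-\varepsilon_{x'}\|\le C\sqrt k\,d(x,x')$. The dual norm of $\|\cdot\|_*$ is at most that of $\|\cdot\|$. Hence $e^{w/2}\le e^{-\theta}+Ce^{-2D}$ on $\pi(B_y)$. Regarding $w$ as a function on $Y$, we get for large $D_\eta$
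\begin{equation}\label{eq:small}
w<-\theta\quad\text{on }B_y,\qquad y\in P .
\end{equation}

\emph{Step 4: comparison of the two weights.} Put $\Omega'=\Theta+\omega_{FS}\ge\Omega/8$. Let $\kappa=c\eta$, with $c$ so small that $\kappa\le1/8$ and $\kappa\psi\ge-\theta/2$. The function $\psi'=\kappa\psi-\theta/2$ takes values in $[-\theta,-\theta/2]$ and satisfies
\[
\Omega'+dd^c\psi'\ge\kappa(\Omega+dd^c\psi)\ge0 .
\]
By \eqref{eq:small}, $\bigcup_yB_y\subset\{w<\psi'\}\subset\{w<-\theta/2\}$. Proposition \ref{prop:weight}(iii) and (P1) now give
\begin{align*}
c\kappa^m|P|&\le\int_{\{w<\psi'\}}(\Omega'+dd^c\psi')^m\le\int_{\{w<\psi'\}}(\Omega'+dd^cw)^m\\
&\le\binom mn\frac2\theta\int_X(-w)\,(\Theta+dd^cw)^n .
\end{align*}
In the last step we used that $w$ depends only on the first factor of $Y$. With \eqref{eq:energy} this yields, for a constant $c'>0$,
\begin{equation}\label{eq:lech}
\sum_i\mu_i\ge c'\eta^m\theta\,|P| .
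\end{equation}

\emph{Step 5: choice of $S$.} Let $S$ give the largest of the $2^{|P|}$ terms in \eqref{eq:gram}. Take $D_\eta$ so large that $c'\eta^m\theta\ge2$. By \eqref{eq:lech},
\[
e^{2\theta|S|}\ge e^{2\theta|S|}\det G_S\ge2^{-|P|}e^{c'\eta^m\theta|P|}\ge e^{c'\eta^m\theta|P|/2}.
\]
Thus $|S|\ge c'\eta^m|P|/4$ and $\det G_S>0$. By maximality,
\[
\frac{\det G_{S\setminus\{y\}}}{\det G_S}\le e^{2\theta}\qquad\text{for }y\in S .
\]
This ratio is a diagonal entry of $G_S^{-1}$. It is therefore the squared norm of the shortest $f\in H_{k'}$ with $\varepsilon_{\pi(y')}(f)=\delta_{yy'}$ for all $y'\in S$. This $f$ is real, and $|f(\pi(y))|\ge c$ by \eqref{eq:tian}. Put $\ell_y=f/|f(\pi(y))|$ and apply \eqref{eq:submean}.
\end{proof}

\subsection{From values to jets}

For $y_1,\dots,y_M\in\widetilde W$, let $\Gamma(y_1,\dots,y_M)$ be the determinant of the covariance of the Gaussian vector $(F_s(y_i))_{i\le M}$ in $\bigoplus_i\R\mathcal V_{y_i}$. It is a deterministic function of the points. Define the open set, invariant under permutations,
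\[
\mathcal A_{M,D}=\Big\{(y_i)\in\widetilde W^M:\ \Gamma(y_1,\dots,y_M)^{1/2}>e^{-DM/6}\prod_i\nu(\pi(y_i))\Big\}.
\]

\begin{cor}\label{cor:cov}
There are $c_1>0$ and $D_1\ge D_0$ such that the following holds for $D\ge D_1$. If $P\subset\widetilde W$ is a finite set of $D$-regular zeros and $1\le M\le\lceil c_1|P|\rceil$, then some $M$ distinct points of $P$ form an element of $\mathcal A_{M,D}$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:select} with $\eta=1/(16m)$, and keep $M$ points of $S$. Let $y=(x,[\lambda])$ be one of them, with $\lambda$ a real unit vector. Corollary \ref{cor:jets} gives sections $\sigma_1,\dots,\sigma_n\in\R H_{k-2k'}$ of bounded norm with the following properties. First, $|\sigma_1(x)|=1$. Second, $\sigma_2,\dots,\sigma_n$ vanish at $x$, and their rescaled derivatives $k^{-1/2}\nabla\sigma_j(x)$ restrict to an orthonormal coframe of $\ker dp$.

Let $u_1,\dots,u_r$ be the standard basis of $\R^r$, and consider the $m$ elements
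\[
\ell_y^2\sigma_1u_a\quad(1\le a\le r),\qquad\ell_y^2\sigma_j\lambda\quad(2\le j\le n)
\]
of $(\R H_k)^r$. Their norms are at most $Ce^{2\eta D}$. Their $1$-jets vanish under the other chosen points, so their polar systems vanish at those points. At $y$ their polar systems form a block triangular matrix, whose determinant is at least $c\,\nu(x)$ in absolute value.

Let $\mathcal F$ be the linear map $s\mapsto(F_s(y_i))_{i\le M}$, so that $\Gamma=\det\mathcal F\mathcal F^*$. For any $mM$ vectors $v_b$ we have $|\det(\mathcal Fv_b)|\le\Gamma^{1/2}\prod_b\|v_b\|$. With the vectors just constructed this gives
\[
\Gamma^{1/2}\ge\prod_i\big(c\,\nu(\pi(y_i))\,e^{-2m\eta D}\big)=\big(ce^{-D/8}\big)^M\prod_i\nu(\pi(y_i)).
\]
It remains to take $D_1$ large.
\end{proof}

\section{Tail asymptotics for Betti numbers}\label{sec:tails}

\subsection{Zeros with small Jacobian}

\begin{lem}\label{lem:KR}
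For $M\ge1$ and $D>0$, the probability that $F_s$ has $M$ distinct zeros which form an element of $\mathcal A_{M,D}$ and all satisfy $0<J<e^{-D/2}$ is at most
\[
\big(Ck^{n/2}e^{-D/3}/M\big)^M .
\]
\end{lem}

\begin{proof}
View $\mathbf F(\mathbf y)=(F_s(y_i))_{i\le M}$ as a section of a Euclidean bundle of rank $mM$ over $\mathcal A=\mathcal A_{M,D}$, which has dimension $mM$. Its Jacobian at a zero is $\prod_iJ(y_i)$. Let $v_\delta$ be the volume of a ball of radius $\delta$ in $\R^{mM}$, and let $\vol_\Omega$ be the Riemannian volume on $\mathcal A$ induced by $\Omega$. By the inverse function theorem,
\[
\sum_{\mathbf y}\ \prod_iJ(y_i)^{-1}\le\liminf_{\delta\to0}\,v_\delta^{-1}\vol_\Omega\{\mathbf y\in\mathcal A:\ |\mathbf F(\mathbf y)|<\delta\},
\]
where the sum runs over the nondegenerate zeros of $\mathbf F$. The density of $\mathbf F(\mathbf y)$ is at most $\Gamma(\mathbf y)^{-1/2}$. By Fatou's lemma and \eqref{eq:nu}, the expectation of the sum is at most
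\[
\int_{\mathcal A}\Gamma^{-1/2}\,d\vol_\Omega\le\big(Ck^{n/2}e^{D/6}\big)^M .
\]
On the event in question the sum is at least $M!\,e^{DM/2}$. We conclude by Markov's inequality and $M!\ge(M/e)^M$.
\end{proof}

\subsection{Zeros near large values}

\begin{lem}\label{lem:large}
Let $D\ge D_0$ and $t>0$. Consider the $D$-regular zeros $y$ such that $|s|>e^{D/2}$ somewhere on $B(\pi(y),3\sqrt{D/k})$. The probability that there are at least $t$ of them is at most
\[
\exp\big(C(kD)^{n/2}-c\,e^DD^{-n}t\big).
\]
\end{lem}

\begin{proof}
Put $\varrho=\sqrt{D/k}$, and let $Q(s)=k^n\int_{\mathcal U}|s|^2\omega^n$, where $\mathcal U$ is the $4\varrho$-neighbourhood of $\R X$. This quadratic form has eigenvalues $q_i\in[0,1]$. By \eqref{eq:tian} its trace is at most $Ck^n\vol\mathcal U\le C(kD)^{n/2}$. Hence
\[
\E\,e^{Q/4}=\prod_i(1-q_i/2)^{-1/2}\le\exp\big(C(kD)^{n/2}\big).
\]
Let $P$ be a finite set of zeros as in the statement. Choose a maximal $8\varrho$-separated subset of $\pi(P)$, and let $N$ be its cardinality. The $\varrho$-neighbourhood of $\pi(P)$ is covered by $N$ balls of radius $9\varrho$, so $|P|\le CND^n$ by Corollary \ref{cor:count}. The concentric balls of radius $4\varrho$ are disjoint, and by \eqref{eq:submean} each contributes at least $ce^D$ to $Q$. Therefore $Q\ge ce^DD^{-n}|P|$, and Markov's inequality applies.
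\end{proof}

\subsection{The upper bound (proof of Theorem \ref{thm:upper})}

Let $T\ge T_0$, where $T_0\ge\max\{D_1,1\}$ is a large constant, and put $b=(kT)^{n/2}$. Fix $W$, and assume the almost sure conclusions of Lemma \ref{lem:morse}. For $i\ge0$, let $P_i$ be the set of zeros in $\widetilde W$ which are $2^iT$-regular but not $2^jT$-regular for any $0\le j<i$. These sets partition the zeros, and $|P_0|\le C_0b$ by Corollary \ref{cor:count}.

Suppose that $\mathcal N_W\ge(C_0+4)b$. Since $\sum_{i\ge1}i^{-2}<2$, we have $|P_i|\ge2b/i^2$ for some $i\ge1$. Put $D=2^iT$. The points of $P_i$ are $D$-regular and not $D/2$-regular, so one of the following cases occurs.

\emph{Case 1: at least $b/i^2$ points of $P_i$ have $J<e^{-D/2}$.} By Corollary \ref{cor:cov}, the event of Lemma \ref{lem:KR} takes place with $M=\lceil c_1b/i^2\rceil$. We have $b\ge k^{n/2}$ and $i^2\le2D$. So for large $T_0$ this case has probability at most
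\[
\big(Ci^2e^{-D/3}\big)^M\le e^{-DM/4}\le\exp\big(-c\,2^ii^{-2}\,Tb\big).
\]

\emph{Case 2: at least $b/i^2$ points of $P_i$ are of the kind counted in Lemma \ref{lem:large}.} We have $(kD)^{n/2}\le D^{n/2}b$. So for large $T_0$ this case has probability at most
\[
\exp\big(CD^{n/2}b-c\,e^DD^{-n-1}b\big)\le e^{-Db}=\exp\big(-2^iTb\big).
\]

Now sum over $i$, using $2^ii^{-2}\ge ci$, and over the finitely many sets $W$. By Lemma \ref{lem:morse} there is a constant $C_*$ such that
\[
\Prob\big(b_*(Z_s)\ge C_*(kT)^{n/2}\big)\le\exp\big(-c\,T(kT)^{n/2}\big)\qquad\text{for all }T\ge T_0 .
\]
The theorem follows on taking $T=(R/C_*)^{2/n}/k$. \qed

\subsection{The lower bound (proof of Theorem \ref{thm:lower})}

Here the constants may also depend on $\Sigma$.

\emph{Step 1: a periodic model.} After rescaling, a closed tubular neighbourhood of $\Sigma$ lies in $(-\pi,\pi)^n$. Identify it with the product of $\Sigma$ and a closed ball in $\R^r$. Extend the projection onto the ball to a smooth $2\pi$-periodic map, and approximate this map in $C^1$ by a trigonometric polynomial $q:\R^n\to\R^r$. By the implicit function theorem there is $\epsilon_0>0$ with the following property. If a smooth map is $\epsilon_0$-close to $q$ in $C^1$ on a period cube, then its zero set has a component diffeomorphic to $\Sigma$ inside that cube. Also $|q(z)|\le Ce^{C|z|}$ on $\C^n$.

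\emph{Step 2: a global section.} Let $T_0\le T\le c_2k$ and $\varrho=\sqrt{T/k}$, and let $\Lambda$ be a large constant. The constants $\Lambda$, $T_0$ and $c_2$ are fixed in this order below. Choose a maximal $\Lambda\varrho$-separated set $\mathcal X\subset\R X$. Once $\Lambda$ is fixed, its cardinality $N$ is comparable to $(k/T)^{n/2}$. For $x\in\mathcal X$, let $\Delta_x$ be the polydisc of radius $\varrho$ in the normal chart at $x$. These polydiscs are disjoint for large $\Lambda$.

For small $c_2$, Lemma \ref{lem:peak} applies to the components of $q(\sqrt{kT}z)$ and gives $\sigma_x\in(\R H_k)^r$. By \eqref{eq:normal} and the inequality of arithmetic and geometric means,
\[
|\sigma_x|\le C\exp\big(C_3T-ck\,d(\cdot,x)^2\big)\qquad\text{on }X .
\]
Put $\sigma=\sum_{x\in\mathcal X}\sigma_x$. By separation, $\sum_{x}e^{-ck\,d(\cdot,x)^2}$ is bounded on $X$, and therefore
\[
\|\sigma\|^2\le CNe^{2C_3T}.
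\]
On $\Delta_x$ we have $|e_x^k|\ge e^{-CT}$, and the terms with $x'\ne x$ contribute at most $C\exp(C_3T-c\Lambda^2T)$ to $|\sigma|$. The constants in these two estimates do not depend on $\Lambda$. Choosing $\Lambda$ and $T_0$ large and $c_2$ small, we get
\begin{equation}\label{eq:model}
\big|\sigma/e_x^k-q(\sqrt{kT}z)\big|\le Ce^{CT}\big(e^{-ck}+e^{-c\Lambda^2T}\big)\le e^{-T}\qquad\text{on }\Delta_x .
\end{equation}

\emph{Step 3: a favourable event.} Put $\tau=e^{-C_3T}$ and
\[
\mathcal K=\big\{s\in(\R H_k)^r:\ |s/e_x^k|\le\tau e^{-T}\text{ on }\Delta_x\text{ for all }x\in\mathcal X\big\}.
\]
Let $s\in\tau\sigma+\mathcal K$, and use the variable $\sqrt{kT}z$, in which $\Delta_x$ has radius $T$. By \eqref{eq:model} and the Cauchy estimates, $s/(\tau e_x^k)$ is $\epsilon_0$-close to $q$ in $C^1$ on $[-T/2,T/2]^n$, provided $T_0$ is large. This cube contains at least $cT^n$ period cubes. Hence
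\[
N_\Sigma(Z_s)\ge cNT^n\ge c(kT)^{n/2}.
\]
Since $\mathcal K=-\mathcal K$, a translation of the Gaussian density gives
\[
\Prob(\tau\sigma+\mathcal K)\ge e^{-\|\tau\sigma\|^2/2}\Prob(\mathcal K)\ge e^{-CN}\Prob(\mathcal K).
\]

\emph{Step 4: the probability of $\mathcal K$.} Expand each component of $s/e_x^k$ as $\sum_\alpha a_\alpha(z/\varrho)^\alpha$. The $a_\alpha$ are centred real Gaussians. By \eqref{eq:tian} and Cauchy's formula on the polydisc of radius $8\varrho$, their standard deviations are at most $e^{CT}8^{-|\alpha|}$. If all the coefficients satisfy $|a_\alpha|\le e^{-CT}2^{-|\alpha|}$, for a suitable $C$, then $s\in\mathcal K$.

\v Sid\'ak's inequality \cite{Si} states that a centred Gaussian measure gives an intersection of symmetric slabs at least the product of their measures. With $g$ a standard Gaussian, it follows that
\[
\Prob(\mathcal K)\ge\prod_\alpha\Prob\big(|g|\le e^{-C_4T}4^{|\alpha|}\big)^{rN}.
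\]
There are at most $CT^n$ indices with $|\alpha|\le C_4T$, and each of the corresponding probabilities is at least $ce^{-C_4T}$. For the other indices $e^{-C_4T}4^{|\alpha|}\ge(4/e)^{|\alpha|}$, so the product of their probabilities is bounded below by a positive constant. Thus $\Prob(\mathcal K)\ge\exp(-CNT^{n+1})$. Altogether,
\[
\Prob\big(N_\Sigma(Z_s)\ge c_3(kT)^{n/2}\big)\ge\exp\big(-C\,T(kT)^{n/2}\big),\qquad T_0\le T\le c_2k .
\]
The theorem follows on taking $T=\max\{T_0,(R/c_3)^{2/n}/k\}$. \qed

\section{Outlook on large deviation principles}\label{sec:outlook}

Corollary \ref{cor:max} identifies $k^{n+1}$ as the speed of the large deviations of $k^{-n}b_*(Z_s)$, but it does not provide a rate function. We do not know whether
\[
k^{-(n+1)}\log\Prob\big(b_*(Z_s)\ge\epsilon k^n\big)
\]
converges. If it does, one may expect the limit to be the least Monge--Amp\`ere energy of a weight which leaves room for $\epsilon k^n$ units of real topology.

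Two further questions are not addressed here. First, Theorem \ref{thm:upper} starts at a large multiple of $k^{n/2}$, and says nothing about deviations just above the mean. Second, we prove no lower bound for the probability of exact maximality. Maximal submanifolds need not exist in general, and even for plane curves we do not know whether the exponent $k^3$ is attained by the curves with exactly Harnack's number of components.

\end{document}
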